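\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{epigraph}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
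\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Mirror symmetry deforms from the large volume limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Homological mirror symmetry for a projective Calabi--Yau manifold is expected to follow, by deformation, from mirror symmetry for the complement of an ample divisor. We prove this implication in dimensions at least three, when the mirror of the complement has products of normal crossings, can be smoothed to first order, and has its line bundles represented by Lagrangian spheres. In general the conclusion holds for a generic B-field; it holds for every B-field if the divisor is smooth, or if the singular mirror lies in some family with smooth total space. No torus action or real structure is required.
\end{abstract}

\maketitle

\epigraph{And the crooked shall be made straight, and the rough places plain.}{Isaiah 40:4}

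\section{Introduction}

Let $M$ be a smooth complex projective variety of dimension $n$ with trivial canonical bundle, and let $D=\bigcup_{p\in P}D_p$ be a reduced ample divisor with simple normal crossings. Give $M$ a K\"ahler form Poincar\'e dual to $D$. The complement $X=M\setminus D$ completes to a Weinstein manifold, and so has a wrapped Fukaya category $\Fuk(X)$.

The closed exact Lagrangians of $X$ are also the objects of Seidel's relative Fukaya category \cite{Seidel-ICM, PS}, in which a holomorphic disk $u$ in $M$ is counted with weight $q^{u\cdot D}$. More generally, given a `B-field' $a\in(\C^*)^P$, one may use the weight $q^{u\cdot D}\prod_p a_p^{u\cdot D_p}$. We write $\Fuk_a(M,D)$ for the resulting category over $\C[[q]]$, and $\Fuk_a(M)$ for the category obtained by inverting $q$. The untwisted case is $a=1$.

Suppose one knows mirror symmetry for the complement:
\begin{equation}\label{open mirror}
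\Fuk(X)\cong\Coh(Y_0),
\end{equation}
where $Y_0$ is a singular projective variety. Statements of this kind are accessible to local methods \cite{GS1, GS2, Kozevnikov}. The strategy of \cite{Seidel-ICM} is to deduce that
\begin{equation}\label{closed mirror}
\Fuk_a(M)\cong\Coh(Y_a)
\end{equation}
for some smoothing $Y_a$ of $Y_0$. Three things stand in the way. One needs closed Lagrangians which generate $\Perf(Y_0)$, so that there is something to deform. The resulting deformation of $\Perf(Y_0)$ might be noncommutative; the boundary of a toric variety, for instance, carries many Poisson structures. Finally, a commutative deformation might have singular generic fiber, or be trivial altogether.

The strategy has been carried out for elliptic curves and K3 surfaces \cite{Lekili-Perutz, Seidel-quartic, Hacking-Keating}, and in higher dimensions for various subvarieties of toric varieties \cite{Sheridan-CY, Sheridan-Smith, GHHPS}. In the higher dimensional cases, the last two difficulties are met by matching the Fukaya category with an explicit mirror family. The versality theorems which do this \cite{Sheridan-versality, GHHPS-integrality} use a large grading group to cut Hochschild cohomology into small pieces. Beyond the toric setting, Bai and Haney \cite{Bai-Haney} embed the perfect complexes on a Floer-theoretic mirror into the Fukaya category. They obtain commutativity from a real structure or assume it, and leave smoothness and generation open.

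For the Weinstein mirrors $\mathbf{W}(\Phi)$ of central fibers $\mathbf{T}(\Phi)$ of Gross--Siebert degenerations \cite{Gross-Siebert, GS2}, the first difficulty was removed by Shende:

\begin{theorem}\cite{GS2, Shende}\label{shende}
Let $\Phi$ be a closed fanifold with simplicial fans. There is an equivalence $\Fuk(\mathbf{W}(\Phi))\cong\Coh(\mathbf{T}(\Phi))$, under which each line bundle is represented by a local system on an embedded Lagrangian copy of $|\Phi|$.
\end{theorem}

Shende names two obstacles between this and mirror symmetry for the general fiber. One is to recognize $\mathbf{W}(\Phi)$ as a divisor complement. The other is that the deformation argument of \cite{GHHPS} needs graded pieces of symplectic cohomology to have dimension at most one. Our purpose is to give a deformation argument which needs no grading, and applies to any pair $(M,D)$ as above.

\vspace{2mm}

We call a variety $Y_0$ {\em polystable} if its irreducible components are smooth and, \'etale locally near each point $y$, it is a product of normal crossings:
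\begin{equation}\label{local model}
x_1=\cdots=x_r=0,\qquad x_j:=x_{j0}\,x_{j1}\cdots x_{jk_j},\quad k_j\ge 1,
\end{equation}
in an affine space with coordinates $x_{ji}$ and $z_l$ centered at $y$. Its {\em strata} are the connected components of intersections of irreducible components. They are smooth, and the $z_l$ are coordinates on the smallest stratum through $y$. A first order deformation of $Y_0$ has local equations $x_j=\epsilon g_j$, and the $g_j$ define a section of $\cT^1=\mathcal{E}xt^1(\Omega^1_{Y_0},\cO_{Y_0})$. We call a section of $\cT^1$, or a deformation inducing it, {\em transverse} if, at every $y$, those $g_j$ which vanish at $y$ have linearly independent derivatives in the $z$ directions. For a Gross--Siebert degeneration which smooths the double locus to first order, the $g_j$ are the slab functions. Note that the total space may be singular, as in $x_{10}x_{11}=qz$.

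\begin{theorem}\label{main}
Assume $n\ge 3$. Let $Y_0$ be a polystable projective variety of dimension $n$, with trivial dualizing sheaf, which admits a transverse first order deformation. Suppose there is an equivalence \eqref{open mirror} under which the powers $\cO(i)$, $i\in\Z$, of some ample line bundle are represented by embedded Lagrangian spheres. Then:
\begin{enumerate}
\item For every $a$ there is a flat projective family $\cY_a\to\Spec\C[[q]]$, with central fiber $Y_0$ and trivial relative dualizing sheaf, such that $\Fuk_a(M,D)\cong\Perf(\cY_a)$.
\item For $a$ in a dense Zariski open set, the generic fiber $Y_a$ is smooth, and homological mirror symmetry \eqref{closed mirror} holds.
\item The same is true for every $a$, in particular for $a=1$, if either $D$ is smooth, or $Y_0$ is a fiber of some flat morphism between smooth varieties.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{fanifold}
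Let $\Phi$ be a closed fanifold with smooth fans, such that $|\Phi|$ is a sphere of dimension at least three and $\mathbf{T}(\Phi)$ satisfies the conditions on $Y_0$ above. If $\mathbf{W}(\Phi)$ is Liouville equivalent to $M\setminus D$, compatibly with grading and orientation data, then the conclusions of Theorem \ref{main} hold. In particular $M$, with a generic B-field, is mirror to a smoothing of $\mathbf{T}(\Phi)$.
\end{corollary}
\begin{proof}
Local systems on $|\Phi|$ are trivial, so Theorem \ref{shende} provides the equivalence and the spheres.
\end{proof}

\begin{remark}
This removes the second of Shende's obstacles for pairs $(M,D)$ as above. We do not address the first, so Corollary \ref{fanifold} is conditional, and mirror symmetry for an arbitrary Gross--Siebert general fiber remains open. We also exclude stacks and require the reduced divisor to be ample, so we do not recover every case of \cite{GHHPS}. The hypotheses of (3) do hold for an anticanonical hypersurface in a smooth toric Fano variety, if the boundary of its Newton polytope has a regular unimodular triangulation \cite{GS1, Shende}.
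\end{remark}

\begin{remark}
Once $Y_a$ is smooth, the choice of objects in the Fukaya category does not matter. By \cite{Ganatra-automatic}, the spheres split-generate any larger version which has open-closed maps with the usual properties, and $QH^*(M)\cong HH^*(Y_a)$. For the relative Fukaya category these maps are constructed in \cite{Sheridan-big, Ganatra-Sheridan}.
\end{remark}

The proof rests on two facts of algebraic geometry. The first is that a nilpotent Hochschild class cannot smooth a singularity (Lemma \ref{nilpotent}). Applied to $H^2(X)$, this shows that all smoothing parameters of $Y_0$ come from disks crossing $D$. Applied to quantum cohomology, it gives the smoothness in (3). The second is that a deformation which smooths $Y_0$ to first order is commutative to all orders (Proposition \ref{commutative}). Otherwise, the leading term of the commutator would produce a nonzero class in $H^{n-2}(Y_0,\cO)=H^{n-2}(S^n)$.

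Several ideas are borrowed. Building the mirror from the Floer cohomology of a sequence of Lagrangians is Seidel's idea \cite{Zaslow}; see also \cite{Lekili-Perutz, Bai-Haney}. Extracting generation from the equality of Kodaira--Spencer and divisor classes goes back to \cite{Sheridan-CY, PS-automatic}. Discarding unwanted deformations because they are obstructed is, in the toric setting, part of the versality argument of \cite{GHHPS-integrality}.

\vspace{2mm}\noindent{\bf Conventions.}
We work over $\C$. Fukaya categories are graded by the holomorphic volume form of $M$. The categories $\Fuk$, $\Coh$ and $\Perf$ are small, pretriangulated and idempotent complete; thus $\Coh$ is the bounded derived category. Relative Fukaya categories include bounding cochains. We pass freely between $A_\infty$ and dg categories.

\section{The relative Fukaya category to first order}

Fix a Liouville domain $W\subset X$ whose completion is that of $X$. Intersection with the $D_p$ identifies $H_2(M,W)$ with $\Z^P$. We write $e_p$ for the standard basis, $u_p=u\cdot D_p$, and $|u|=\sum u_p$.

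Choose a rational polyhedral cone of effective ample divisors supported on $D$, with $D$ in its interior. Let $R$ be the completed monoid ring of the lattice points in the dual cone. It is a complete noetherian local ring, with monomials $q^u$. Each $e_p$ occurs as an exponent, and every nonzero exponent has $|u|\ge 1$. A B-field $a$ defines a specialization
\begin{equation}\label{specialize}
R\to\C[[q]],\qquad q^u\mapsto a^uq^{|u|}.
\end{equation}
We use the following two results.

\begin{itemize}
\item[(F1)] \cite{PS} There is a curved $A_\infty$ category $\cF$ over $R$, with finite free morphism modules, whose reduction modulo the maximal ideal is the category $\cF_0$ of closed exact branes in $W$. The coefficient of $q^u$ in its operations counts disks of class $u$.
\item[(F2)] \cite{Sheridan-big, Ganatra-Sheridan} For any full subcategory $\cA$ of branes with bounding cochains, there is a homomorphism of graded algebras $\CO:QH^*(M;R)\to HH^*(\cA)$. By the divisor axiom, it sends $[D_p]$ to the Kodaira--Spencer class $KS_p$, obtained by applying the derivation $q^u\mapsto u_pq^u$ to the operations (cf.\ \cite[\S 2.8]{PS-automatic}).
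\end{itemize}
The category $\Fuk_a(M,D)$ is obtained from $\cF$ via \eqref{specialize}. As quantum cohomology vanishes above degree $2n$, (F2) gives
\begin{equation}\label{KS nilpotent}
KS_p^{\,n+1}=0.
\end{equation}

For $|u|=1$, the coefficient of $q^u$ in the operations of $\cF$ is a Hochschild cocycle. We denote its class by $b_u\in HH^2(\cF_0)$, and put $b_p=b_{e_p}$. For toric hypersurfaces, the identification of these classes with elements of symplectic cohomology is \cite[Prop.\ 6.11]{GHHPS}; see also \cite{Sheridan-versality, Tonkonog}. We give the argument in our setting, where it is simplified by the fact that all components of $D$ have weight one.

\begin{proposition}\label{first order}
If $|u|=1$, then $b_u=0$ unless $u$ is one of the $e_p$. The image of the closed-open map $SH^2(X)\to HH^2(\cF_0)$ is spanned by the $b_p$ and the image of $H^2(X)$.
\end{proposition}

\begin{proof}
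{\em Step 1: disks of degree one.} Use almost complex structures of contact type along $\partial W$, and Hamiltonian terms supported in $W$. Consider a stable curve with boundary on our branes. A nonconstant sphere component has $|u|\ge 1$, since $|u|$ is its area. So does any disk component which leaves $W$, by the integrated maximum principle \cite[Lem.\ 7.2]{Abouzaid-Seidel}. All other components have class zero. Hence a stable curve with $|u|=1$ has exactly one component of nonzero class. If this is a sphere, then it is simple, has Chern number zero, and passes through $W$, where we are free to perturb. Such configurations occur in codimension two.

For $|u|=1$, let $c_u$ be the Hochschild cochain counting disks of class $u$ with one interior marked point mapped to $D$. Since $D$ misses $W$, the component of nonzero class always carries the marked point, so no unstable disk can bubble off. Ordinary domain-dependent perturbations therefore make $c_u$ a cocycle. For the same reason, its class is unchanged if we vary these perturbations, or vary the symplectic form away from $W$ within its relative class.

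We have $[c_u]=b_u$. Indeed, the disks defining $b_u$ in \cite{PS} are stabilized by marking their intersections with auxiliary divisors disjoint from $W$. Adding a marked point on $D$, with pulled back perturbation data, multiplies the count by $u\cdot D=1$. Now interpolate to data which do not depend on the auxiliary points, and forget those points.

By this invariance we may deform the symplectic form near $D$ into the normal form used in \cite{GP-PSS, GP-rings}, and use almost complex structures which preserve $D$. The component of nonzero class meets $W$, so is not contained in $D$. Thus all $u_p\ge 0$, which proves the first assertion.

\vspace{1mm}
{\em Step 2: symplectic cohomology.} We recall the results of \cite{GP-PSS, GP-rings}. One computes $SH^*(X)$ using Hamiltonians $H\ge 0$ on $M$ whose flows preserve $D$. Up to small perturbations, $H$ vanishes on a Liouville domain containing $W$, and equals $\lambda(r-1)$ on a collar further out, where $r$ is the Liouville coordinate. Only orbits and trajectories in $X$ are counted. Filtering by the winding number around $D$ gives a convergent spectral sequence
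$$E_1=\bigoplus_{v\in\Z_{\ge 0}^P}H^{*-2|v|}(S_v)\ \Longrightarrow\ SH^*(X).$$
Here $S_0=X$, and $S_v$ is the normal torus bundle over the open part of $\bigcap_{v_p>0}D_p$. The identification of $E_1$ is by the low energy log PSS map. In particular, $1\in H^0(S_{e_p})$ is the leading term of the cochain $\beta_p$ counting PSS thimbles which meet $D$ only once, in $D_p$, at the tip. This count is defined for $\lambda>1$. It is a cocycle, because breaking along orbits in $D$ is excluded by the estimate recalled in Step 3, and sphere bubbling has codimension two as in Step 1.

In degree two, $E_1=H^2(X)\oplus\bigoplus_pH^0(S_{e_p})$, and each $S_{e_p}$ is connected. So $SH^2(X)$ is spanned by the $\beta_p$ and the image of $H^2(X)$.

\vspace{1mm}
{\em Step 3: $\beta_p$ maps to $b_p$.} Take the disks defining $c_{e_p}$, and turn on a Hamiltonian term $X_H\otimes\gamma$ near the marked point. Here $d\gamma\le 0$ is supported in a cap around that point and, once $\gamma$ is fully turned on, has integral $-1$. Then insert a neck of growing length between the cap and the rest of the disk. Breaking along an orbit in $X$ gives the closed-open image of $\beta_p$.

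Breaking along an orbit in $D$ is ruled out by the estimate of \cite{GP-rings}. Suppose a circle of the neck is mapped close to $D$ by a solution $w$. Let $\Sigma$ be the union of the disk bounded by this circle with the part of the remaining domain which is mapped beyond a generic level of $r$ in the collar. Write $\theta$ for the Liouville form. On that level $\theta(X_H)-H=\lambda$, so the integrated maximum principle gives
$$0\le E(w|_\Sigma)\le 1+\int_{\partial\Sigma}(w^*\theta-H\gamma)\le 1+\lambda\int_{\partial\Sigma}\gamma=1-\lambda,$$
which is absurd. A sphere inside $D$ has $|u|\ge 1$ and would have to be attached to another component meeting $D$, so cannot occur. Other spheres are as in Step 1. The remaining ends of the parametrized moduli spaces are the terms of a Hochschild coboundary.
\end{proof}

\section{Localizing a deformation of $\Perf$}\label{localizing}

In this section, $Y_0$ is a connected reduced projective scheme with $H^1(\cO)=0$, and $\cO(1)$ is very ample with $H^{>0}(\cO(k))=0$ for $k>0$. Put $S=\bigoplus_{k\ge 0}H^0(\cO(k))$. For $f\in S$ homogeneous of positive degree, let $U_f$ be the affine open set where $f\neq 0$. Recall that on a closed subscheme of $\mathbb{P}^N$, over any ring, $N+1$ consecutive powers of $\cO(1)$ split-generate $\Perf$.

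Let $(R,\fm)$ be any complete noetherian local $\C$-algebra with residue field $\C$. Let $\cC$ be an $R$-linear dg category whose morphism complexes are perfect over $R$. Suppose given a fully faithful functor $\cC\otimes_R\C\to\Perf(Y_0)$, and objects $L_i\in\cC$, $i\in\Z$, lifting the $\cO(i)$. Write $\cA$ for the full subcategory on the $L_i$, and $\cA_0=\cA\otimes_R\C$. Then $HH^*(\cA_0)=HH^*(Y_0)$.

By an {\em associative deformation} of $\cO_{Y_0}$ over $R$, we mean the inverse limit of a compatible system of sheaves of flat associative $R/\fm^N$-algebras, beginning with $\cO_{Y_0}$. The following is a variant of a standard construction with $\Z$-algebras; compare \cite{DeDeken-Lowen}.

\begin{lemma}\label{sheaf}
The category $\cA$ determines an associative deformation $\cB$ of $\cO_{Y_0}$, compatibly with base change. If $R=\C[\epsilon]/\epsilon^2$, the class of $\cB(U_f)$ in $HH^2(U_f)$ is the restriction of the class of $\cA$ in $HH^2(Y_0)$.
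\end{lemma}

\begin{proof}
For $i<j$, the reduction of $\cA(L_i,L_j)$ has cohomology only in degree zero. So $\cA(L_i,L_j)$ is quasi-isomorphic to a free $R$-module $B(i,j)$ in degree zero. Put $B(i,i)=R$, and $B(i,j)=0$ for $i>j$. This defines an ordinary $R$-linear category $B$ with $B(i,j)\otimes_R\C=S_{j-i}$. It is quasi-isomorphic to the directed subcategory of $\cA$, so there is a functor $F:B\to\cA$.

It suffices to construct $\cB$ when $\fm$ is nilpotent. Let $\Sigma_f$ be the set of morphisms of $B$ which reduce to powers of $f$. We check that it admits a calculus of fractions.

Let $\phi:i\to j$ be any morphism, and let $t:i\to i'$ lift $f^k$. We seek $t'\in\Sigma_f$ and $\phi'$ with $t'\phi=\phi't$. Suppose inductively that $t'\phi-\phi't=\sum r_\nu\psi_\nu$ with $r_\nu\in\fm^l$. Let $t''$ be a lift of $f^k$ starting at the target of $t'$. As $S$ is commutative, $t''\psi_\nu\equiv\psi'_\nu t$ modulo $\fm$ for some $\psi'_\nu$. Then
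$$t''t'\phi-\Big(t''\phi'+\sum r_\nu\psi'_\nu\Big)t\in\fm^{l+1}B,$$
which completes the induction. Next suppose $\phi t=0$ with $\phi\in\fm^lB$. By flatness, $f^k$ kills the image of $\phi$ in $\fm^l/\fm^{l+1}\otimes S$. So $t'\phi\in\fm^{l+1}B$ for any lift $t'$ of $f^k$. Repeating, some element of $\Sigma_f$ kills $\phi$ on the left. The opposite conditions hold by symmetry.

The morphisms in the localization $B_f$ are thus filtered colimits $B_f(i,j)=\varinjlim B(i,j')$, taken over $j\to j'$ in $\Sigma_f$. They are flat over $R$, and reduce to $H^0(U_f,\cO(j-i))$. If $U_g\subset U_f$, the elements of $\Sigma_f$ are invertible in $B_g$ modulo $\fm$, hence invertible. So there are canonical functors $B_f\to B_g$. The presheaf $U_f\mapsto B_f(i,j)$ is a finite extension of copies of $\cO(j-i)$, so its \v{C}ech complexes for covers of $U_f$ by such open sets are exact. It therefore defines a sheaf $\cB(i,j)$. We set $\cB=\cB(0,0)$.

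For the last assertion, let $G:B\to B_f$ be the localization. Extension of scalars is given on right modules by $(G_!N)(i)=\varinjlim N(i')$, taken over $i'\to i$ in $\Sigma_f$. So $G_!$ is exact, and kills every module which vanishes on all sufficiently negative objects. The cohomology of the cone of
\begin{equation}\label{yoneda comparison}
B(-,j)\to F^*\cA(-,L_j)
\end{equation}
is such a module. Thus $G_!F^*$ restricts to an $R$-linear functor $\cA\to\Perf(B_f)$ sending $L_j$ to $j$. Its reduction is $E\mapsto\varinjlim R\Gamma(E(k))=R\Gamma(U_f,E)$, that is, restriction to $U_f$. When a functor lifts to first order deformations of its source and target, their two classes agree in the Hochschild cohomology of the functor. Here that group is $HH^2(U_f)$.
\end{proof}

\begin{proposition}\label{equivalence}
If $\cB$ is commutative, it is the structure sheaf of the formal completion of a flat projective $R$-scheme $\cY$, and there is an $R$-linear equivalence $\Perf(\cC)\cong\Perf(\cY)$ carrying the $L_i$ to the powers of an ample line bundle.
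\end{proposition}

\begin{proof}
The ringed space $(Y_0,\cB)$ is a flat formal scheme over $R$, and $\cL_j=\cB(0,j)$ is a line bundle on it lifting $\cO(j)$. Since $H^1(\cO)=0$, we have $\cL_j\cong\cL_1^{\otimes j}$. By Grothendieck's existence theorem, these data come from a projective scheme $\cY\subset\mathbb{P}^N_R$. Composition defines a functor $G:B\to\Perf(\cY)$ with $G(j)=\cL_j$. By Nakayama's lemma, $B(i,j)\to R\Hom(\cL_i,\cL_j)$ is a quasi-isomorphism for $i<j$.

Right $B$-modules are now graded modules over $\bigoplus_{k\ge0}H^0(\cL_k)$, with the object $i$ in degree $-i$, and $G_!$ is sheafification. Again it kills the cone of \eqref{yoneda comparison}. So
$$\Psi=G_!F^*:\Mod\cA\to\QCoh(\cY)$$
sends $L_j$ to $\cL_j$, and is a quasi-isomorphism on $\cA(L_i,L_j)$ for $i<j$. Modulo $\fm$, the $L_i$ with $i<j$ split-generate, so the reduction of $\Psi$ is a quasi-isomorphism on $\cA_0(L_i,L_j)$ for every $i$. The morphism complexes on both sides are perfect over $R$, so $\Psi$ is fully faithful on $\cA$ by Nakayama's lemma. As the $\cL_j$ are compact generators, $\Psi$ is an equivalence.

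An object $K\in\cC$ gives an $\cA$-module, hence a complex $\Psi K$ on $\cY$. Each $R\Hom(\cL_i,\Psi K)=\cC(L_i,K)$ is perfect over $R$. By Beilinson's resolution, the pushforward of $\Psi K$ to $\mathbb{P}^N_R$ is perfect, so $\Psi K$ has bounded coherent cohomology. Its derived restriction to $Y_0$ is perfect, and every closed point of $\cY$ lies in $Y_0$, so $\Psi K$ is perfect. Finally, $\cC\to\Perf(\cY)$ is fully faithful modulo $\fm$, hence fully faithful.
\end{proof}

\section{Nilpotent Hochschild classes}

Let $Y$ be a reduced local complete intersection over an algebraically closed field $k$ of characteristic zero. On an affine open set, a Hochschild $2$-cocycle is the sum of a symmetric cocycle and a skew biderivation, and this splits $HH^2$ \cite{Barr}. The symmetric part is a commutative first order deformation, that is, a section of $\cT^1$. We obtain a linear map
$$\sigma:HH^2(Y)\to H^0(Y,\cT^1).$$

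\begin{lemma}\label{nilpotent}
Let $c\in HH^2(Y)$ be nilpotent for the cup product.
\begin{enumerate}
\item If $c$ is locally symmetric, then $\sigma(c)$ vanishes in $\cT^1\otimes k(y)$ for every closed point $y$.
\item If $Y$ is polystable, then $\sigma(c)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write the complete local ring at $y$ as $A=Q/(F_1,\ldots,F_r)$, with $Q$ a power series ring and the $F_j$ a regular sequence without linear terms. Then $\cT^1\otimes k(y)=k^r$. The algebra $\Ext^*_A(k,k)$ is a free module over the central polynomial ring $k[\chi_1,\ldots,\chi_r]$ of Eisenbud operators \cite[\S\S 9.1, 10.2]{Avramov}. Consider the ring homomorphism $HH^*(Y)\to\Ext^*_A(k,k)$. It sends a deformation $F_j=\epsilon g_j$ to the obstruction to lifting the module $k$. By the construction of the $\chi_j$, this obstruction is $\pm\sum g_j(y)\chi_j$, which is nilpotent only if every $g_j(y)=0$. This proves (1).

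In the polystable case, $A=A'[[z]]$ as in \eqref{local model}, so $\Ext^*_A(k,k)=\Ext^*_{A'}(k,k)\otimes\bigwedge^*\langle\partial_{z_l}\rangle$. A skew biderivation acts on $k$ through its value at $y$. Derivations preserve minimal primes in characteristic zero \cite{Seidenberg}, so they are tangent to all strata, and this value lies in $\bigwedge^2\langle\partial_{z_l}\rangle$. It is therefore central and nilpotent. So the symmetric part of $c$ also acts nilpotently, and $\sigma(c)$ vanishes in every fiber. But locally
$$\cT^1=\bigoplus_j\cO/(x_j/x_{j0},\ldots,x_j/x_{jk_j})$$
is a sum of structure sheaves of reduced subschemes. Hence $\sigma(c)=0$.
\end{proof}

\section{Hodge-theoretic considerations}

An associative deformation $\cB$ of $\cO_{Y_0}$ over $\C[[q]]$ determines a commutative first order deformation: the sheaf $\cB/q^2$ with the product $\frac12(fg+gf)$. Let $s(\cB)\in H^0(\cT^1)$ be its class. Locally, this is the symmetric part of the class of $\cB/q^2$.

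\begin{proposition}\label{commutative}
Let $Y_0$ be a polystable projective variety of dimension $n$, with trivial dualizing sheaf and $H^{n-2}(Y_0,\cO)=0$. If $s(\cB)$ is transverse, then $\cB$ is commutative.
\end{proposition}

We first fix notation for the strata. Codimensions are taken in $Y_0$. In a stratum $S$, the union $\partial S$ of the smaller strata is a simple normal crossings divisor. The strata containing a given stratum $K$ form the face poset of a product of simplices, the cell of $K$. In the coordinates \eqref{local model} at a general point of $K$, the facets of this cell correspond to the variables $x_{ji}$: the associated stratum $S$ is where all the other $x$ variables vanish, and $x_{ji}$ is an equation for $K$ in $S$. Orient the cells, the vertices positively, and write $[S:K]=\pm1$ for the incidence numbers. With these signs we have a resolution
\begin{equation}\label{resolution}
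0\to\cO_{Y_0}\to\bigoplus_{\operatorname{codim}S=0}\cO_S\xrightarrow{\ \delta\ }\bigoplus_{\operatorname{codim}S=1}\cO_S\xrightarrow{\ \delta\ }\cdots
\end{equation}
Indeed, locally it is a tensor product of the usual resolutions for normal crossings.

Each stratum has a nowhere vanishing logarithmic volume form $\Omega_S$ on $(S,\partial S)$, such that
\begin{equation}\label{residues}
\Res_K\Omega_S=[S:K]\,\Omega_K.
\end{equation}
To construct these, restrict a generator of the dualizing sheaf to the components, and use \eqref{residues} as an inductive definition. It is consistent in codimension one because the residues from the two branches are opposite. It is consistent in higher codimension because iterated residues anticommute, as do incidence numbers, and any two facets of a cell are joined by a chain of adjacent facets.

\begin{proof}[Proof of Proposition \ref{commutative}]
Suppose not, and let $q^c$ be the largest power of $q$ dividing all commutators. Then
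$$\{f,g\}=q^{-c}[\tilde f,\tilde g]\bmod q$$
is independent of the lifts $\tilde f,\tilde g$, and defines a nonzero skew biderivation $\pi$ of $\cO_{Y_0}$. Each ideal $(x_{ji})$ is an intersection of minimal primes, so is preserved by derivations. Hence $\pi$ restricts on each stratum to a bivector field $\pi_S$ which is logarithmic along $\partial S$.

\vspace{1mm}
{\em Step 1: the bracket respects the smoothing.} Let $K$ be a stratum of positive codimension with $\pi_K=0$. Work in the complete local ring at a general point of $K$, and define vector fields $v_{ji}$ on $K$ by
$$v_{ji}(h)=\frac{\{x_{ji},h\}}{x_{ji}}\bigg|_K.$$
We claim that
\begin{equation}\label{balanced}
\sum_i v_{ji}=0\qquad\text{for each }j.
\end{equation}
Fix a regular function $h$. The operator $\xi=q^{-c}[-,\tilde h]$ is a derivation of $\cB$. It therefore acts on the commutative first order deformation, which has equations $x_j=qg_j$. There we may write $\xi(x_{ji})=\mu_{ji}x_{ji}+q\nu_{ji}$, where $\mu_{ji}$ restricts to $v_{ji}(h)$ on $K$. Applying $\xi$ to the equation $x_j=qg_j$ and dividing by $q$ gives, on $Y_0$,
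$$\Big(\sum_i\mu_{ji}\Big)g_j+\sum_i\nu_{ji}\frac{x_j}{x_{ji}}=\{g_j,h\}.$$
Restrict to $K$. The second term vanishes since $k_j\ge1$, and the right hand side vanishes since $\pi_K=0$. By transversality $g_j|_K\neq0$, so \eqref{balanced} follows.

\vspace{1mm}
{\em Step 2: a cocycle of holomorphic forms.} Let $\alpha_S=\iota_{\pi_S}\Omega_S$, a logarithmic form of degree $\dim S-2$. Suppose $K\subset S$ has local equation $x=0$. Write
$$\pi_S=x\partial_x\wedge v+\pi',\qquad\Omega_S=d\log x\wedge\Omega',$$
where $v,\pi',\Omega'$ involve neither $\partial_x$ nor $dx$. Then, with a universal sign,
\begin{equation}\label{alpha local}
\alpha_S=\pm\,\iota_v\Omega'+d\log x\wedge\iota_{\pi'}\Omega'.
\end{equation}
In particular $\Res_K\alpha_S=[S:K]\,\alpha_K$.

Let $m$ be the largest codimension of a stratum on which $\pi$ is nonzero, and put $d=n-2-m$. For $S$ of codimension $m$, the $d$-form $\alpha_S$ has no residues, so is holomorphic. These forms make up a nonzero element $\alpha$ of degree $m$ in the complex
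$$C^{\bullet}=\bigoplus_{\operatorname{codim}S=\bullet}H^0(S,\Omega^d_S),$$
whose differential $\delta$ is pullback of forms, with the signs $[S:K]$.

Let $K$ have codimension $m+1$, and let $S\supset K$ correspond to $x_{ji}$. Since $\pi_K=0$, the bivector $\pi'$ is divisible by $x_{ji}$, so the second term of \eqref{alpha local} pulls back to zero on $K$. Thus $\alpha_S|_K=\pm[S:K]\,\iota_{v_{ji}}\Omega_K$. By \eqref{balanced},
$$(\delta\alpha)_K=\pm\sum_{j,i}\iota_{v_{ji}}\Omega_K=0.$$

\vspace{1mm}
{\em Step 3: the cocycle is not exact.} This is the positivity argument familiar from limit mixed Hodge theory; compare \cite{Guillen-Navarro}. There is nothing to prove if $m=0$. Otherwise, let $\kappa$ be the Fubini--Study form of a projective embedding. The pairing
$$\langle\phi,\psi\rangle_S=(\sqrt{-1})^{d^2}\int_S\phi\wedge\overline\psi\wedge\kappa^2$$
is positive definite on holomorphic $d$-forms on a stratum $S$ of codimension $m$. Suppose $\alpha=\delta\eta$. Summing over strata $T$ of codimension $m-1$, we get
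$$\sum_S\langle\alpha_S,\alpha_S\rangle_S=\sum_T\sum_{S\subset T}[T:S]\,\langle\alpha_S,\eta_T\rangle_S=\sum_T\sum_{S\subset T}\langle\Res_S\alpha_T,\eta_T\rangle_S.$$
Each inner sum on the right vanishes. Indeed, as a current on $T$, $\bar\partial\alpha_T$ is a constant multiple of $\sum_S\Res_S\alpha_T$, and the form $\overline\eta_T\wedge\kappa^2$ is $\bar\partial$-closed. Hence $\alpha=0$, which is false. So $H^m(C^\bullet)\neq0$.

\vspace{1mm}
{\em Step 4: conjugation.} Compute $H^*(Y_0,\cO)$ using the Dolbeault resolutions of the terms of \eqref{resolution}. The conjugates of holomorphic forms make up a sub double complex on which $\bar\partial=0$. By Hodge theory on each stratum, its inclusion is a quasi-isomorphism. Therefore $\overline{H^m(C^\bullet)}$ is a direct summand of $H^{m+d}(Y_0,\cO)=H^{n-2}(Y_0,\cO)=0$. This is a contradiction.
\end{proof}

\begin{remark}
For $n=2$ the hypothesis on $H^{n-2}$ always fails, as it should: K3 surfaces have noncommutative deformations.
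\end{remark}

\section{Proof of Theorem \ref{main}}

Replace $\cO(1)$ by a power, so that it is very ample and its positive powers have no higher cohomology. Let $L_i$ be the sphere representing $\cO(i)$. After applying the backward Liouville flow, we may assume that each $L_i$ lies in $W$. We have
$$H^*(Y_0,\cO)=HF^*(L_i,L_i)=H^*(S^n).$$
As $n\ge3$, this vanishes in degrees $1$, $2$ and $n-2$. The vanishing in degree two shows that each $L_i$ admits a bounding cochain over $R$. Choose one, and let $\cA$ be the resulting $R$-linear category. Bounding cochains change the first order terms only by coboundaries, so these are still given by the $b_u$, now restricted to $HH^2(\cA_0)=HH^2(Y_0)$. Put
$$s_p=\sigma(b_p)\in H^0(Y_0,\cT^1).$$

\begin{lemma}\label{span}
The span of the $s_p$ contains the class of every first order deformation of $Y_0$.
\end{lemma}

\begin{proof}
Since $X$ is Weinstein, the closed-open map $SH^*(X)\to HH^*(\Fuk(X))$ is an isomorphism \cite{Ganatra-duality, CDGG, GPS}. Restriction $HH^*(\Coh(Y_0))\to HH^*(\cA_0)$ is also an isomorphism, because $\Coh(Y_0)$ is a full subcategory of $\Mod\cA_0=\QCoh(Y_0)$ containing $\cA_0$ \cite[\S 4.4]{Lowen-VdB}. By Proposition \ref{first order}, $HH^2(Y_0)$ is spanned by the $b_p$ and the image of $H^2(X)$. The map $H^*(X)\to HH^*(Y_0)$ is multiplicative, so this image consists of nilpotent classes. They are killed by $\sigma$, by Lemma \ref{nilpotent}(2). Thus the $s_p$ span $\sigma(HH^2(Y_0))$, which contains the classes in question.
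\end{proof}

Transversality is a Zariski open condition on a section $s$ of $\cT^1$. Indeed, the condition at a point $y$ is constructible in $(s,y)$ and, in the model \eqref{local model}, stable under small changes of both; and $Y_0$ is proper. By hypothesis and Lemma \ref{span}, the set
$$V=\Big\{a\in(\C^*)^P:\ \sum a_ps_p\text{ is transverse}\Big\}$$
is therefore open and dense.

\vspace{2mm}
{\em Proof of (1).} Let $\cB$ be the associative deformation over $R$ attached to $\cA$ by Lemma \ref{sheaf}, and let $\cB_a$ be its specialization under \eqref{specialize}. By that lemma and Proposition \ref{first order}, $s(\cB_a)=\sum a_ps_p$. By Proposition \ref{commutative}, $\cB_a$ is commutative for $a\in V$. Now expand a commutator in $\cB(U_f)$ in a topological basis over $R$. Each coefficient $\sum r_uq^u$ satisfies $\sum_{|u|=l}r_ua^u=0$ for all $l$ and all $a\in V$. These sums are finite and $V$ is dense, so the coefficient is zero. Thus $\cB$ is commutative. Proposition \ref{equivalence} gives a flat projective scheme $\cY$ over $R$, with $\Perf(\cA)\cong\Perf(\cY)$. Its relative dualizing sheaf is a line bundle which is trivial on $Y_0$, hence is trivial since $H^1(Y_0,\cO)=0$.

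For any $a$, let $\cY_a$ be the specialization of $\cY$. Let $\cC$ be the category of all closed exact branes with bounding cochains over $\C[[q]]$, for this B-field. A closed exact brane has finite dimensional total $\Hom$ to every object of $\Fuk(X)$. Its mirror thus has finite dimensional total $\Ext$ to every skyscraper sheaf, and so is perfect. Proposition \ref{equivalence} therefore applies to $\cC$, and gives $\Fuk_a(M,D)\cong\Perf(\cY_a)$.

Inverting $q$ gives $\Fuk_a(M)\cong\Perf(Y_a)$. So for (2) and (3), it only remains to prove that $Y_a$ is smooth.

\vspace{2mm}
{\em Proof of (2).} Let $a\in V$, and let $y\in Y_0$ be a closed point. The complete local ring of $\cY_a$ at $y$ is cut out in $\C[[x,z,q]]$ by equations $F_j=x_j-qG_j$, where the $G_j$ reduce to the components $g_j$ of $\sum a_ps_p$. Let $J$ be the set of $j$ with $g_j(y)=0$. By transversality, we may choose coordinates $z_j$, for $j\in J$, so that $\partial g_j/\partial z_{j'}(y)=\delta_{jj'}$ for $j,j'\in J$. Put $\xi_j=\partial_{z_j}$ for $j\in J$, and $\xi_j=x_{j0}\partial_{x_{j0}}$ for $j\notin J$.

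On $\cY_a$, every $\xi_j(F_{j'})$ is divisible by $q$. For $j\notin J$ the quotient has value $\delta_{jj'}g_j(y)$ at $y$, and for $j,j'\in J$ it has value $-\delta_{jj'}$. So the matrix of quotients is invertible, and $q^r$ lies in the ideal of maximal minors of the relative Jacobian matrix. Every point of $Y_a$ specializes to some such $y$, so $Y_a$ is smooth.

\vspace{2mm}
{\em Proof of (3).} If $D$ is smooth then, being ample, it is irreducible. Transversality is unaffected by scaling, so $V=\C^*$.

Suppose instead that $Y_0$ is a fiber of a flat morphism between smooth varieties. Its normal bundle is trivial and surjects onto $\cT^1$, so $\cT^1$ is generated by classes of first order deformations. By Lemma \ref{span}, it is generated by the $s_p$. Fix any $a$. For each $p$, consider the homomorphism
$$R\to\C[[q]][\epsilon]/\epsilon^2,\qquad q^u\mapsto a^uq^{|u|}+\epsilon\,u_p\,a^uq^{|u|-1}.$$
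It is well defined because $|u|\ge1$ for $u\neq0$. Pulling back $\cY$ gives a first order deformation of $\cY_a$ over $\C[[q]]$, and hence a section $\tau_p$ of the relative sheaf $\cT^1$ of $\cY_a$. This sheaf is locally the cokernel of a Jacobian matrix, so its formation commutes with base change. On $Y_0$, the section $\tau_p$ restricts to
$$\sigma\Big(\sum_{|u|=1}u_p\,a^u\,b_u\Big)=a_ps_p.$$
By Nakayama's lemma and properness, the $\tau_p$ generate $\cT^1$ on all of $\cY_a$.

Now pass to the geometric generic fiber $\overline Y$. There the Hochschild class of our first order deformation is $q^{-1}KS_p$, because $\Perf(\cA)\cong\Perf(\cY)$ is $R$-linear. This class is locally symmetric, and it is nilpotent by \eqref{KS nilpotent}. By Lemma \ref{nilpotent}(1), every $\tau_p$ vanishes at every closed point of $\overline Y$. As they generate, $\cT^1_{\overline Y}=0$. For a local complete intersection, this says that the Jacobian matrix has full rank everywhere. So $Y_a$ is smooth. $\square$

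\begin{remark}
By Lemma \ref{span}, a general smoothing parameter in $H^0(Y_0,\cT^1)$ which comes from a first order deformation is that of some $\cY_a$. The equivalence \eqref{open mirror} was used only to place the closed Lagrangians in $\Perf(Y_0)$, and to know that $SH^2(X)\to HH^2(Y_0)$ is onto. We never needed to know which class in $HH^2(Y_0)$ corresponds to which component of $D$.
\end{remark}

\end{document}
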